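# A Higman embedding theorem without flats

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable recursively presented group $R$ embeds in a finitely presented group in which each subgroup is conjugate into $R$, infinite cyclic, infinite dihedral, or acylindrically hyperbolic. The image of $R$ is malnormal and has the congruence extension property. In particular, the embedding creates no new copy of $\mathbb Z^2$ or of a Baumslag–Solitar group. Consequently Higman's theorem holds inside the class of groups without Baumslag–Solitar subgroups, and inside the class of CSA groups without involutions. Also, one finitely presented group without Baumslag–Solitar subgroups contains every hyperbolic group.

## 1. Introduction

By Higman's theorem [Hi], a finitely generated group is a subgroup of a finitely presented group exactly when it is recursively presented. The classical proofs pay for finite presentability with commutation relations, so the host contains $\mathbb Z^2$ even if the embedded group does not. Our main result is that this price need not be paid.

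**Theorem A.** *Every countable recursively presented group $R$ has an embedding $R\hookrightarrow\Gamma$ such that:*

1. *$\Gamma$ is finitely presented.*
2. *$R$ is malnormal in $\Gamma$.*
3. *$R$ has the congruence extension property in $\Gamma$.*
4. *Every subgroup of $\Gamma$ that is not conjugate into $R$ is infinite cyclic, infinite dihedral, or acylindrically hyperbolic.*
5. *Every element of $\Gamma$ that is not conjugate into $R$ has infinite order and cyclic centralizer. Every Baumslag–Solitar subgroup of $\Gamma$, and in particular every $\mathbb Z^2$, is conjugate into $R$.*

Conditions (4) and (5) allow Higman's theorem to be restricted to classes of groups defined by algebraic signs of negative curvature.

**Corollary B.** *Let $\mathcal C$ be the class of*

- *(a) groups without $\mathbb Z^2$ subgroups, or*
- *(b) groups without Baumslag–Solitar subgroups, or*
- *(c) torsion-free groups in which nontrivial elements have cyclic centralizers, or*
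- *(d) CSA groups without involutions, or*
- *(e) groups in which every subgroup is virtually cyclic or contains $F_2$.*

*A finitely generated group in $\mathcal C$ is recursively presented if and only if it embeds in a finitely presented group in $\mathcal C$.*

**Corollary C.** *There is a finitely presented group without Baumslag–Solitar subgroups that contains every hyperbolic group. There is a finitely presented torsion-free group with cyclic centralizers that contains every torsion-free hyperbolic group.*

### 1.1. Background

A subgroup $R\le\Gamma$ is *malnormal* if $R\cap gRg^{-1}=1$ for all $g\notin R$. It has the *congruence extension property* (CEP) if every normal subgroup of $R$ is the intersection of $R$ with a normal subgroup of $\Gamma$. A group is *CSA* if its maximal abelian subgroups are malnormal. A group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a hyperbolic space. Such a group contains $F_2$ and has no commensurated infinite cyclic subgroup [Os2].

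Higman's theorem has been refined to preserve solvability of the word problem [Cl], its complexity [BORS], and asphericity [Sa]. Recent work gives hosts with higher finiteness properties [BM, OAI]. To our knowledge, none of these results controls the abelian subgroups of the host.

The closest earlier result is due to Wagner [Wa], who answered a question of Osin by proving (1)–(3). His embedding is also undistorted and preserves solvability of the word problem; we make no claim about those two properties here. In his groups the noise letters commute with rule letters, so (5) fails. Ol'shanskii [Ol] obtained a malnormal embedding satisfying a form of the Tits alternative, with a host that is finitely generated but not finitely presented.

Conditions (2) and (4) are the familiar algebraic consequences of being hyperbolic relative to $R$, apart from finite subgroups. Relative hyperbolicity itself is out of reach, because a peripheral subgroup of a finitely presented group is finitely presented. Even one non-hyperbolic finitely presented group without Baumslag–Solitar subgroups is not easy to find; see Brady [Br] and Italiano–Martelli–Migliorini [IMM]. Theorem A says that such groups contain every recursively presented group without Baumslag–Solitar subgroups.

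### 1.2. Proofs of Corollaries B and C

Finitely generated subgroups of finitely presented groups are recursively presented. Conversely, let $R\in\mathcal C$ be recursively presented, and take $\Gamma$ from Theorem A. By malnormality, a nontrivial element of $R$ has the same centralizer in $R$ and in $\Gamma$. Cases (a), (b), (c) and (e) now follow from (4) and (5).

In case (d), $\Gamma$ has no involutions and has abelian centralizers. A maximal abelian subgroup lying in $R$ is malnormal by (2). Any maximal abelian subgroup not conjugate into $R$ has the form $\langle g\rangle$. If $x\langle g\rangle x^{-1}\cap\langle g\rangle\ne1$, then $\langle g\rangle$ is commensurated in $\langle x,g\rangle$. This group is then cyclic by (4), so $x\in\langle g\rangle$.

For Corollary C, the finite presentations of hyperbolic groups can be enumerated [Pa], and torsion-freeness is decidable for them. Apply Theorem A to the free product of all hyperbolic groups, or of all torsion-free ones. ∎

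### 1.3. Approach

We first enlarge $R$ to a six-generated group $R^+$. The host will be an amalgam
$$\Gamma=G_{R^+}*_H G .$$
Here $G$ is torsion-free hyperbolic, $G_{R^+}$ is hyperbolic relative to $R^+$, and $H$ is finitely generated and malnormal in $G$. Bass–Serre theory then gives (2) and (4). The relators of $H$ hold in $G$, and in $G_{R^+}$ they become the relators of $R^+$, so the latter are redundant. Comparing two embeddings of one finitely generated group in this way goes back to Higman and Aanderaa [Hi, Aa].

The difficulty is that $H$ must carry an infinite computation and still be malnormal. Such a subgroup cannot be expected to be quasiconvex, which is the territory of Swarup's question [Mi]. We take $H=\pi_1Y$, where $Y$ is the space-time diagram of a machine, with noise added in the manner of Rips [Ri] and Wise [Wi]. Noise repeats from place to place, and this normally destroys malnormality.

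We remove the repetition by passing to larger and larger finite covers and colouring their edges, as in small cancellation labellings [Oj]. Each cover and its colouring are built by the machine during the preceding stage, much as in self-simulating tilings [DRS]. Colours are constant on walls, so a short part of a cell determines the whole cell, as in a Tanner code [Ta].

### 1.4. Organization of the article

Section 2 collects preliminaries, and Section 3 constructs $R^+$. Sections 4 and 5 define the machine and its complexes. Section 6 constructs the finite covers, and Section 7 chooses the program and the colours. Section 8 proves that $H$ is malnormal. Section 9 proves Theorem A.

## 2. Preliminaries

### 2.1. Small cancellation complexes

Complexes are combinatorial and two-dimensional. A path *runs along* a cell if it is a subpath of the boundary cycle, read in either direction. A *piece* is a path that runs along two different cells, or along one cell in two positions. A complex is $C'(1/10)$ if every piece is shorter than a tenth of the perimeter of each cell involved. A finite $C'(1/10)$ complex has a torsion-free hyperbolic fundamental group.

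A path is *taut* if it is reduced and no subpath runs along more than half of a cell. We use two standard facts about a simply connected $C'(1/10)$ complex.

- **(G)** Every nonempty reduced closed path has a subpath that runs along more than $7/10$ of a cell. This is Greendlinger's lemma [LS, Ch. V].
- **(Q)** If all cells are $k$-gons with $k>10$ and pieces have length at most 1, then a taut path is at most twice as long as the distance between its ends.

For (Q), a reduced diagram between the path and a geodesic is a ladder [MW, Theorem 9.4]. Each cell of the ladder has at most $k/2$ edges on the path and at least $k/2-2$ on the geodesic.

Call a combinatorial map $Y\to X$ *complete* if:

- it is locally injective on 1-skeleta, and
- every path of $Y$ whose image runs along at least a tenth of a cell of $X$ runs along a cell of $Y$ mapped to that cell.

**Lemma 2.1.** *Let $Y\to X$ be complete, with $Y$ connected and $X$ simply connected and $C'(1/10)$. Then the map is injective on vertices, and every geodesic of $X$ with ends in $Y$ lies in $Y$.*

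*Proof.* A shortest path between two distinct vertices with the same image could be shortened, by (G) and completeness. This proves injectivity.

Let $\alpha$ be a geodesic of $X$ with ends in $Y$, and let $\beta$ be a shortest path in $Y$ with the same ends. By induction on $|\alpha|$, it suffices to show that the last edge of $\alpha$ lies in $Y$. If it does not, $\alpha\beta^{-1}$ is reduced, and we apply (G). The resulting subpath lies neither in $\alpha$ nor in $\beta$. It has at most half of the cell on $\alpha$, hence more than a fifth on $\beta$. So the cell lies in $Y$, and it contains the last edge of $\alpha$, a contradiction. ∎

**Lemma 2.2.** *Let $Y\to X$ be complete, with $Y$ connected and $X$ finite and $C'(1/10)$. Suppose that for any two distinct vertices of $Y$ there is a bound on the length of taut paths of $X$ that lift at both. Then $H=\pi_1Y$ embeds in $\pi_1X$ as a malnormal subgroup.*

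*Proof.* By Lemma 2.1, $\tilde Y$ embeds convexly in $\tilde X$. Suppose $1\ne h\in H\cap gHg^{-1}$ with $g\notin H$. Then $h$ has infinite order and preserves $\tilde Y$ and $g\tilde Y$.

Suppose these two subcomplexes are disjoint, and let $\sigma$ be a shortest path between them. For large $t$, join the ends of $\sigma$ and $h^t\sigma$ by long geodesics $\alpha\subset\tilde Y$ and $\alpha'\subset g\tilde Y$. Apply (G) to this quadrilateral.

If the resulting subpath has a tenth of the cell on $\alpha$, then the cell lies in $\tilde Y$. It then contains no edge of $\sigma$ or $h^t\sigma$, so the subpath lies in the geodesic $\alpha$, which is impossible. The same holds for $\alpha'$. So the subpath covers less than $\frac1{10}+\frac12+\frac1{10}$ of the cell, a contradiction.

Hence $\tilde Y$ and $g\tilde Y$ share a vertex $v$, and they share the geodesics from $v$ to $h^tv$. These project to arbitrarily long taut paths that lift at the images of $v$ and $g^{-1}v$ in $Y$. Those images are distinct because $g\notin H$. ∎

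### 2.2. Absorbing subgroups

Call $R\le\Gamma$ *absorbing* if conditions (2) and (4) of Theorem A hold. This relation is transitive.

We use Osin's trichotomy [Os2, Theorem 1.1]. A group acting acylindrically on a hyperbolic space has bounded orbits, or is virtually cyclic and contains a loxodromic element, or is acylindrically hyperbolic.

**Lemma 2.3.** *Let $Q$ be torsion-free hyperbolic and let $E$ be malnormal in $Q$. Then $P$ is absorbing in any amalgam $P*_EQ$.*

*Proof.* In the Bass–Serre tree, only the identity fixes two edges at a $Q$-vertex. So only the identity fixes two $P$-vertices, and $P$ is malnormal. Segments of length 3 have trivial stabilizers, so the action is acylindrical [MO, Lemma 5.2].

A subgroup with bounded orbits is conjugate into $P$ or $Q$. Subgroups of $Q$ are cyclic or acylindrically hyperbolic. A virtually cyclic subgroup with a loxodromic element acts faithfully on a line, so it is $\mathbb Z$ or $D_\infty$. ∎

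### 2.3. Parameters

Parameters are chosen in the order
$$B\ \ll\ n_1\ \ll\ C_0\ \ll\ C_1\ \ll\ D_0\ \ll\ q\ \ll\ D\ \ll\ n_0 ,$$
each large in terms of its predecessors. The complexes $\Sigma$ and $\Sigma'$ below are fixed right after $B$. The number $q$ is prime. We put
$$k=B(B+1),\qquad \ell_n=2^{2^n},\qquad L_n=2^{\,n-n_1},\qquad M_n=\ell_n^{C_1}.$$

## 3. Initial Embedding

Following an idea of Ol'shanskii [Ol], we give every word in the generators of $R$ a name of its own. Enumerate the nonempty words in the generators of $R$ and their inverses as $w_1,w_2,\dots$. In the free group $F=F(a,c,d)$ put
$$A_i=a^{2i}\,c\,d^{4i+2}\,c\,a^{-2i}.$$

The Stallings graph of $E=\langle A_1,A_2,\dots\rangle$ is an $a$-ray with a loop $cd^{4i+2}c$ at its vertex $2i$. So the $A_i$ form a free basis of $E$. Every nontrivial reduced closed path traverses one of these loops, and the label of that loop can be read at only one vertex. So $E$ is malnormal.

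Let $F'$ be a copy of $F$, with words $A_i'$. The elements $w_iA'_i$ form a free basis of a subgroup of $R*F'$, as one sees by retracting to $F'$. Define
$$R^+=(R*F')\ *_{\,w_iA_i'=A_i}\ F .$$

**Lemma 3.1.** *The subgroup $R$ is absorbing in $R^+$. The group $R^+$ has a recursively enumerable presentation on the six generators of $F$ and $F'$ with the following property. Each relator has the form $\rho=g_1\cdots g_{2t}$, with $g_i$ letters and $t$ even. The positions $0,\dots,2t$ are computably sorted into seven classes, so that distinct positions $i$ in one class give distinct elements $g_1\cdots g_i$. These elements remain distinct in $\bar R^+$ for every quotient $\bar R$ of $R$.*

*Proof.* The first claim follows from Lemma 2.3, applied twice.

For $w=w_i$ put $T_w=A_iA_i'^{-1}$, so that $T_w=w$ in $R^+$. Take as relators:

- $T_wT_xT_{wx}^{-1}$, for all words $w$ and letters $x$;
- $T_r$, where $r$ is a defining relator of $R$ or a word $xx^{-1}$.

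Setting $x=T_x$ recovers the presentation of the amalgam.

Each relator is a concatenation of at most six reduced words of $F$ or $F'$, and each of these has length divisible by 4. Sort position $i<2t$ by the word that contains $g_{i+1}$, and put position $2t$ in a class by itself. The claim follows because $F$ and $F'$ embed in every $\bar R^+$. ∎

## 4. The Machine

A *configuration* is a finite tape of cells $0,1,2,\dots$, each with a symbol from a fixed finite alphabet, together with three permutations $p_1,p_2,p_3$ of the cells, the *pointers*. A symbol records whether its cell is an end of the tape. In an *initial* configuration the pointers are trivial.

One head, controlled by a fixed universal Turing machine, moves on the tape. Besides the usual operations, it can:

- append a cell at the right end, fixed by all pointers;
- exchange the $p_r$-images of the scanned cell and its right neighbour;
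- emit a bit;
- start a firing squad at cell 0.

The firing squad is a fixed cellular automaton that brings all cells to a firing state simultaneously, in time linear in the length of the tape [Wk]. On firing, each cell keeps only a *final symbol*, which the head has written on a separate track. The run then ends. There are three kinds of final symbols.

- A *blank*.
- An *entry symbol*. It names the symbols of a cell of an initial configuration and of its neighbours.
- An *output symbol*. A relator $g_1\cdots g_{2t}$ from Lemma 3.1 is recorded in a *block* of $t+1$ consecutive cells. The $i$-th of them records $i$ mod 4, whether $i=0$ or $i=t$, the classes of the positions $i$ and $2t-i$, and, for $i\ge1$, the letters $g_i$ and $g_{2t+1-i}$.

A final configuration will contain at most one block.

A configuration is a directed graph whose edges are labelled by *ports*. The ports are left, right, $p_r^{\pm1}$, and three loops $o,+,-$ at every cell. Each port is a partial injection. The *view* of a cell is the tree of reduced walks of length at most 3 from it through the non-loop ports, with the symbols met. There are finitely many views.

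Each cell at time $s+1$ has a *parent* at time $s$. A cell is child 0 of itself, and an appended cell is child 1 of the former last cell. Each edge at time $s+1$ has a natural *route*, a walk of length at most 2 between the parents of its ends. For example, after an exchange the new pointer of the scanned cell has the route "right, then $p_r$". The view of a cell determines its children, their symbols, and their outgoing edges with routes and child numbers of the targets.

## 5. Complexes Associated to the Machine

### 5.1. Letters

The complex $\Sigma$ has vertex set $\mathbb Z/k$. Its edges are called *letters*, and a letter of *type* $j$ goes from $j$ to $j+1$. Let $N$ be a prime, specified in §5.2. The letters are the following.

- *Horizontal letters* $(\pi,a,a',j,\nu)$. Here $\pi$ is a port, $a$ and $a'$ are symbols, $j$ is the type, and $\nu\in\mathbb Z/N$ is the *index*.
- *Up* and *down letters* $(V,\epsilon,j,\nu)$, and *tree letters* $(V,\epsilon,j)$, where $V$ is a view having a child numbered $\epsilon$. A cell with an entry symbol is given one child, and the other final cells none.
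- *Output letters*. For each view $V$ of an output cell and each *side* $\varsigma\in\{1,2\}$, there is a letter $z_\varsigma(V)$. It has type 0 if the cell has even position in the block, and type 2 otherwise. For views $V,V'$ of consecutive output cells, with $V$ even, there is a *middle letter* $x(V,V')$ of type 1. For a view $V$ of an end of the block there is a letter $y(V)$ of type 1.

Put $\kappa=1$ on horizontal letters with port $+$, $\kappa=-1$ on those with port $-$, and $\kappa=0$ on all other letters.

A configuration $C$ gives a graph $Z(C)$ mapping to $\Sigma$. Its vertices are the pairs $(u,j)$ with $u$ a cell. For each edge from $u$ to $u'$ with port $\pi$, and all $j$ and $\nu$, there is an edge from $(u,j)$ to $(u',j+1)$. Its letter is $(\pi,a,a',j,\nu)$, where $a,a'$ are the symbols of $u,u'$.

Give each horizontal letter $\lambda$ a code word $w_\lambda$ in $\{p_1,p_2\}$. The code words are distinct and have a common length, logarithmic in the number of letters. The *entry route* of $\lambda$ is $w_\lambda$, then $p_3$, then $w_\lambda$ reversed, with all intermediate cells blank and not ends of the tape.

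### 5.2. Cells

Every cell of $\Sigma$ is a $k$-gon that reads one letter of each type, in cyclic order and in the positive direction. All but two or three of its letters are horizontal and form its *bottom*.

A bottom is built from a tree $T$. This tree is either one view, or two views whose roots are joined by a route. A *state* is a vertex of $T$ together with an *offset* in $\{-1,0,1,2\}$. A *move* crosses an edge of $T$, or uses the port $\pm$ to change the offset by $\pm1$, or uses the port $o$.

A *tour* is a closed walk that crosses every edge of $T$ and makes $B+1$ consecutive $o$-moves at every state. We shall have $|T|=O(\log k)$, so there is a tour of length $O(B\log k)=o(k)$. Hence, for large $B$, any two states are joined by a walk of length $k-2$, and by one of length $k-3$, in which every subwalk of length $k/25$ contains a tour. Fix such walks. A bottom is such a walk, spelled in horizontal letters.

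The cells come in the following *families*. Each family also fixes the type of its first letter.

- **(C1)** For each $(V,\epsilon)$: a down letter, a bottom, a tree letter.
- **(C2)** For each $(V,\epsilon)$: an up letter, a down letter, a bottom.
- **(C3)** For each $(V,\epsilon)$ with $V$ not final, each edge leaving that child, and each view $V'$ at the end of its route: the horizontal letter of that edge, a down letter for $V'$, a bottom, an up letter for $V$.
- **(C4)** For views $V,V'$ of entry cells, and each edge leaving the cell named by $V$ whose target has the symbol named by $V'$: the same pattern as in (C3). The route is the entry route of the first letter.
- **(C5)** For each side $\varsigma$: *rungs*, reading $z_\varsigma(V)\,x(V,V')\,z_\varsigma(V')$ and a bottom, and *caps*, reading $z_\varsigma(V)\,y(V)$ and a bottom. The route of a rung is the tape edge between the two cells.

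In each case the bottom goes from the root of $V'$ (of $V$, if there is no $V'$) to the root of $V$. It starts at the offset $\kappa(\text{first letter})$ and ends at offset 0. So $\kappa$ sums to zero around every cell.

Number the families $\sigma=1,\dots,c$. Then $c=O(k)$, with a constant independent of $N$. Choose a prime $N$ with $kc<N\le2kc$. Entry routes then have length $O(\log k)$, as promised.

A family of kind (C1)–(C4) has one cell for each $\nu\in\mathbb Z/N$. A family of kind (C5) has one cell, with $\nu=0$. In the cell $(\sigma,\nu)$, number the letters $i=0,\dots,k-1$. The $i$-th letter, if it has an index, has index $\nu+i\sigma$.

**Lemma 5.1.** *Two consecutive letters lie on at most one cell of $\Sigma$. So pieces have length at most 1.*

*Proof.* Suppose both letters have indices. Their difference is $\sigma$ or $-(k-1)\sigma$, and these $2c$ residues are distinct because $N>kc$. So $\sigma$ is known. The types then give $i$, and an index gives $\nu$.

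A tree letter determines $\sigma$, and its neighbour then gives $\nu$. Next to an output letter, the type gives $i\neq0$, and the index $i\sigma$ gives $\sigma$. Two consecutive output letters name their cell. ∎

### 5.3. The complex of a sequence of runs

Let $I$ be an initial configuration and let $\hat\Sigma\to\Sigma$ be a finite cover. Identify the fibres over all $k$ vertices with one set $\Xi$. Products of complexes below are fibre products over $\Sigma$.

A final configuration *encodes* $(I,\hat\Sigma)$ if two conditions hold.

- Its entry cells are indexed by pairs $(i,\xi)$, with $i$ a cell of $I$ and $\xi\in\Xi$, and their symbols name $i$.
- For each edge of $Z(I)\times\hat\Sigma$ with letter $\lambda$, the entry route of $\lambda$ leads from the entry cell of its source to the entry cell of its target.

Such a configuration exists, using $O(|I||\Xi|)$ cells. Give each entry cell an outgoing and an incoming binary tree of blank cells, with edges $p_1,p_2$. Match their leaves by $p_3$, and extend the three partial injections to permutations. We call this the *gadget*.

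A run $C_0,\dots,C_S$ whose final configuration encodes $(I,\hat\Sigma)$ gives a complex $U$ over $\Sigma$, as follows.

- Its *levels* are $Z(C_0),\dots,Z(C_S)$ and $Z(I)\times\hat\Sigma$. The vertices of the last level are the children of the entry cells.
- For each child $v$ of a cell $u$ and each $j$, add the tree letter and all up letters from $(u,j)$ to $(v,j+1)$. Add all down letters from $(v,j)$ to $(u,j+1)$. These edges are *vertical*.
- If there is a block $u_0,\dots,u_t$, add *middle vertices* $m_0,\dots,m_t$. Join consecutive ones by middle letters, directed from even to odd. For each side, add a $z$-edge from $(u_i,0)$ to $m_i$ if $i$ is even, and from $m_i$ to $(u_i,3)$ if $i$ is odd. Add $y$-edges from $m_0$ to $(u_0,2)$ and from $m_t$ to $(u_t,2)$.
- Attach every cell of §5.2 at every place where its views occur.

The cap of side 2 at $m_t$ is called the *check cell*.

Now suppose that for each $n\ge n_0$ we have a finite cover $\Sigma_n$ and a run from an initial configuration $I_n$ that ends by encoding $(I_{n+1},\Sigma_{n+1})$. Let $U_n$ be its complex, and put
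$$\Pi_n=\Sigma_{n_0}\times\dots\times\Sigma_n .$$
The last level of $U_n\times\Pi_n$ equals the first level of $U_{n+1}\times\Pi_{n+1}$. Glue these complexes together, and let $Y$ be an infinite component of the result. One exists, because every vertex is joined to the finite first level.

A vertex of $U_n\times\Pi_n$ that is not on its last level is in *stage* $n$. It has a cell $i$ and a time $s$, and $m_i$ is given those of $u_i$. Vertical edges between two stages are *switch edges*; they can be recognized from their letters. Let $Y^-$ be $Y$ with the lifts of the check cells removed.

**Lemma 5.2.**

*(a) The map $Y\to\Sigma$ is complete. More precisely, a path of $Y$ whose image runs along a cell and includes $k/25$ consecutive edges of its bottom runs along a lift of that cell.*

*(b) The group $\pi_1Y^-$ is free of finite rank, and $Y$ contains a lift of every check cell.*

*Proof.* (a) The edges at a vertex have distinct letters, by construction. The path contains a tour, and a tour lies in one level. Reading it shows that the views of the cell occur at this place. So the cell was attached there, and it lifts at every point of $\Pi_n$. By local injectivity the whole path follows that lift. Finally, a path along a tenth of a cell includes $k/25$ consecutive edges of its bottom.

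(b) We build $Y^-$ from its first level by two kinds of elementary expansion: adding a new vertex with one edge, and adding a new edge with a cell that crosses it once.

For each new level, first add the vertices with their tree edges. Then add the down edges by (C1), the up edges by (C2), and the horizontal edges by (C3) or (C4).

For a block, add $m_0$ with its $z_1$-edge. Add its $y$-edge and its $z_2$-edge by the two caps. Then add each $m_i$ with its middle edge, and its two $z$-edges by the two rungs. Add the last $y$-edge by the cap of side 1. Only the check cell is left unused.

So $Y^-$ is homotopy equivalent to a finite graph. Also, $Y$ meets every level, and each $Z(C_s)$ is connected, so $Y$ contains a lift of every check cell. ∎

## 6. Finite Covers

### 6.1. A map to a right-angled building

**Lemma 6.1.** *There are a finite regular cover $\Sigma'\to\Sigma$ and finite elementary abelian 2-groups $W_j$, $j\in\mathbb Z/k$, with the following property. Each edge $e$ of $\Sigma'$ of type $j$ has basis vectors $\alpha(e)\in W_{j-1}$ and $\beta(e)\in W_{j+1}$ attached to it, such that:*

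*(i) distinct edges with the same source have distinct $\alpha$, and distinct edges with the same target have distinct $\beta$;*

*(ii) a positive path $efe'$ runs along a cell if and only if $\beta(e)=\alpha(e')$.*

*Proof.* Subdivide each cell into $k$ squares, by joining its centre to the midpoints of its edges. By Lemma 5.1 the links are simple and have no triangles, so the square complex is non-positively curved.

A hyperplane runs parallel to edges of a single type $j$. It crosses terminal halves of edges of type $j-1$ and initial halves of edges of type $j+1$. Let $\alpha(e)$ and $\beta(e)$ be the hyperplanes that cross the initial and terminal halves of $e$.

In the universal cover, (i) holds because hyperplanes do not self-osculate. The "only if" part of (ii) is clear. If $\beta(e)=\alpha(e')$, then $f$ lies in the convex carrier of this hyperplane. So $ef$ and $fe'$ are corners of cells. Both cells contain the unique edge dual to the hyperplane at the midpoint of $f$, so they coincide.

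The group $\pi_1\Sigma$ is hyperbolic and cubulated. By Agol [Ag] and Haglund–Wise [HW], its quasiconvex subgroups are separable. So there is a finite regular cover in which distinct lifts of any one hyperplane have carriers at distance greater than 2. Properties (i) and (ii) descend to this cover. Let $W_j$ have as basis its hyperplanes of type $j$. ∎

Let $W$ be the graph product of the $W_j$ over the $k$-cycle, so that $W_j$ commutes with $W_{j\pm1}$. It is a right-angled Coxeter group. It acts geometrically on Bourdon's building $\mathcal B$ [Bo], whose cells are the elements of $W$, whose edges are the cosets of the $W_j$, and whose vertices are the cosets of the $W_{j-1}W_j$. This is a simply connected complex of $k$-gons with pieces of length at most 1. In particular $W$ is hyperbolic.

Give each vertex $v$ of $\tilde\Sigma$ a *frame* $\mathrm F(v)\in W$ and a *counter* $m(v)\in\mathbb Z$, so that along an edge $e$ from $v$ to $v'$,
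$$\mathrm F(v')=\mathrm F(v)\,\alpha(e)\beta(e),\qquad m(v')=m(v)+\kappa(e).$$
This is consistent around a cell $e_1\cdots e_k$. Indeed, put $b_j=\beta(e_{j-1})=\alpha(e_{j+1})$. Then the source of $e_j$ has frame $wb_{j-1}b_j$, for a fixed $w\in W$.

The group $\pi_1\Sigma'$ acts on frames through a homomorphism $\theta$ to $W$. Passing to a further finite regular cover, we assume that $\theta$ takes values in $[W,W]$.

Send an edge $e$ of type $j$ with source $v$ to the edge $\mathrm F(v)\alpha(e)W_j$ of $\mathcal B$. This defines a map $\tilde\Sigma\to\mathcal B$, which is locally injective by (i). The image of a positive path $efe'$ runs along a cell exactly when $\beta(e)=\alpha(e')$. So, by (ii) and Lemma 5.1, taut paths go to taut paths. By (Q), **the frames along a taut path form a uniform quasigeodesic in $W$.**

### 6.2. Walls

A *row* is a residue class mod $B$ in $\mathbb Z/k$, and a *column* is a residue class mod $B+1$. Call both *lines*. Each type lies on one row and one column, and these meet only in that type.

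For a line $J$, let $W_J$ be generated by the $W_j$ with $j\in J$. An edge $e$ with source $v$ has two *walls*,
$$\mathrm{wall}_J(e)=\mathrm F(v)\alpha(e)W_J,$$
one for each line $J$ through its type. All edges of a cell with types in $J$ have the same $J$-wall, namely $wW_J$. We write $m(e)$ for the counter of the source of $e$.

**Lemma 6.2.** *There is $c_0>0$ with the following property. If one wall is chosen for each edge of a taut path of length $L$ in $\tilde\Sigma$, then at least $c_0L$ distinct walls are chosen.*

*Proof.* First, $W_J\cap uW_{J'}u^{-1}$ is finite unless $J=J'$ and $u\in W_J$. To see this, take $u$ shortest in its double coset. By Kilmoyer's theorem [GP, Theorem 2.1.12], the intersection is generated by Coxeter generators. In the right-angled case these have types in $J\cap J'$ and commute with every letter of $u$. If $J\ne J'$, there is at most one such type. If $J=J'$, then $u$ has a letter of a type outside $J$, and that type is adjacent to at most one type in $J$.

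Hence the $r$-neighbourhoods of two distinct walls meet in a set whose diameter is bounded in terms of $r$ [Hr, Proposition 9.4].

Consecutive edges of a reduced path have no common wall. Indeed, a common wall forces them to have the same type $j$. Their cosets then differ by a nontrivial element of $W_{j\pm1}$, which is not in $W_J$.

Walls are convex. By the Morse lemma, the frames stay uniformly close to a wall between any two choices of it. So there is a constant $M$ with the following property. For each $i$, one of the walls chosen at edges $i$ and $i+1$ is chosen for the first or last time within distance $M$ of $i$. Thus $L-1$ is at most $2(2M+1)$ times the number of chosen walls. ∎

### 6.3. The covers $\Sigma_n$

For $A\subseteq\mathbb Z/k$, let $r_A$ be the retraction of $W$ that kills the $W_j$ with $j\notin A$. Compose each $r_A$ with the integral Tits representation of $W$, and reduce mod $\ell_n$. Let $\bar W_n$ be the image of $W$ under the product of all these maps.

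Since $r_Ar_{A'}=r_{A\cap A'}$, all the retractions descend to $\bar W_n$. The abelianization of $W$ is a quotient of $\bar W_n$. Matrix entries grow at most exponentially with word length, so nontrivial elements of $W$ of length at most a fixed multiple of $2^n$ survive in $\bar W_n$.

Let $\Sigma_n\to\Sigma'$ be the cover given by the kernel of $(\theta,\kappa):\pi_1\Sigma'\to\bar W_n\times\mathbb Z/\ell_n$. Its size is $\ell_n^{O(1)}$. An edge of $\Sigma_n$ has a counter mod $\ell_n$ and two walls, which are now cosets in $\bar W_n$. Its image in $\Sigma'$ is its *sheet*.

**Lemma 6.3.**

*(a) An edge of $\Sigma_n$ is determined by its sheet, its counter and its two walls.*

*(b) Lemma 6.2 holds in $\Sigma_n$ for paths of length $L_n$.*

*Proof.* (a) The retractions show that the images of $W_J$ and $W_{J'}$, for the row and column through $j$, meet in $W_j$. So the frames $x,x'$ of two edges with the same data satisfy $x^{-1}x'\in W_j$. The edges have the same sheet, so $x^{-1}x'$ dies in the abelianization. Hence $x=x'$. As the counters agree too, the edges are equal.

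(b) Suppose two $J$-walls along the path become equal in $\bar W_n$. They have representatives differing by an element $u$ of length $O(L_n)$, and $u\,r_J(u)^{-1}$ dies in $\bar W_n$. For large $n_1$ this element is trivial in $W$, so the walls were already equal. ∎

## 7. The Main Machine

### 7.1. Colours

An edge $e$ of $\Pi_n$ has a sheet in each factor. Let $\delta_n(e)$ be the deck transformation of $\Sigma'$ that carries its sheet in $\Sigma_{n-1}$ to its sheet in $\Sigma_n$, with $\delta_{n_0}=1$. This function is constant on each component of $\Pi_n$.

A *colouring* $f_n$ assigns an element of $\mathbb F_q$ to every tuple consisting of a deck transformation, a line $J$, a coset of $W_J$ in $\bar W_n$, and a residue mod $\ell_n$. For an edge $e$ of $\Pi_n$ and a line $J$ through its type, put
$$f_n(e,J;y)=f_n\big(\delta_n(e),J,\mathrm{wall}_J(e),m(e)+y\big),\qquad a_n(e,J)=\sum_{i=n_0}^n f_i(e,J;0).$$
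In $f_i$, the wall and the counter are taken in the factor $\Sigma_i$. The colourings are chosen in §7.4.

### 7.2. The program

Enumerate the relators of $R^+$ so slowly that the relator $\rho_n$, if there is one at step $n$, is produced in at most $n$ steps. Every relator occurs as some $\rho_n$ with $n\ge n_0$.

The configuration $I_n$ has $\ell_n$ cells. It holds the text of a program and the numbers $n_0$ and $n$. The program reads its own text from the tape, so it can describe $I_{n+1}$. It does the following.

1. It walks across the tape, and then extends the tape to $M_n$ cells.
2. It computes the covers $\Sigma_i$ for $i\le n+2$ and the colourings $f_i$ for $i\le n+1$.
3. It installs the gadget for $(I_{n+1},\Sigma_{n+1})$ by adjacent exchanges, using a fixed sorting algorithm. It writes the final symbols, including a block for $\rho_n$. It fills the stores and transfer registers described in §7.3.
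4. It fires.

The sequence of *pointer tables* met in step 3 depends only on $I_{n+1}$ and $\Sigma_{n+1}$. During the first $\ell_n-1$ steps of the run, no cell is appended and no pointer is changed.

### 7.3. Memos and registers

Put $\pi_0=1$. For $1\le j\le D$, let $\pi_j$ be twice the $j$-th prime above $\sqrt{\ell_n}$. Then $\pi_j\le\ell_n$, and the least common multiple of the $\pi_j$ is at least $\ell_n^{D/2}$. Put $\gamma_j(s)=\lfloor s/\pi_j\rfloor$ mod $\ell_n$.

**Lemma 7.1.** *If $0<|s-s'|<\ell_n^{D/2}$, there is a $j$ such that $\gamma_j(s-i)\ne\gamma_j(s'-i)$ for all $i$.*

*Proof.* If $\ell_n\nmid s'-s$, take $j=0$. Otherwise write $s'-s=\ell_nt$, and choose $j$ with $\pi_j\nmid t$. If the two floors differed by $\ell_nr$, then $\ell_n|t-r\pi_j|<\pi_j\le\ell_n$. This gives $t=r\pi_j$, a contradiction. ∎

Besides its symbol, each cell carries a *memo*, from a finite alphabet that may depend on the parameters up to $D$. Memos have no effect on the machine. During a run, the memo of a cell is a fixed function of the symbols and memos in its parent's view. Memos implement three things.

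- There are $D$ tokens. Token $j$ starts at cell 0 and shuttles at unit speed between cell 0 and a mark at cell $\pi_j/2$.
- Each cell has a *store* of bounded size, initially empty.
- A finite automaton travels with the head and reads the emitted bits as commands. A command overwrites the store of the scanned cell, or adds 1 to one of its registers.

*Registers* are elements of $\mathbb Z/\ell_n$ attached to cells. They are not written on the tape, and will be visible only through colours. Cell $i$ at time $s$ has three kinds.

- *Position registers*: the $D_0$ digits of $i$ in base $\ell_n$.
- *Clock registers*: the values $\gamma_j(s-i)$ for $0\le j\le D$.
- *Transfer registers*: $D_0$ of them for each letter of $\Sigma$ and each line through its type. They are 0 until step 3.

The following rule holds.

> **(R)** Each register of a cell equals the same register of its parent, or of its parent's left neighbour, plus 0 or 1. The choice is determined by the symbols and memos in the parent's view.

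Indeed, clock registers shift to the right, and at cell 0 they are incremented when the tokens arrive. Before appending a cell, the head stores the increments of the position digits in the last cell.

Fix a simple *serial numbering* of the triples consisting of a cell of $I_{n+1}$, a wall of $\Sigma_{n+1}$ and a residue mod $\ell_{n+1}$. We choose $D_0$ so that serial numbers, like cell numbers, have at most $D_0$ digits in base $\ell_n$.

Step 3 of the program prepares each entry cell $(i,\xi)$ as follows. Its store receives the initial memo of cell $i$ of $I_{n+1}$. For each letter $\lambda$, let $\varepsilon$ be the lift of $\lambda$ to $\Sigma_{n+1}$ with source $\xi$. For each line $J$ through the type of $\lambda$:

- The store receives the sheet of $\varepsilon$ and the values $f_{n+1}(\delta,J,\mathrm{wall}_J(\varepsilon),m(\varepsilon)+y)$. Here $\delta$ runs over all deck transformations, and $y$ runs over 0 and the initial register values of cell $i$.
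- The transfer registers for $(\lambda,J)$ receive the digits of the serial number of $(i,\mathrm{wall}_J(\varepsilon),m(\varepsilon))$.

The amount of stored data is bounded independently of $n$.

### 7.4. Choice of the colourings

We choose $f_n$, given the earlier colourings, so that it passes two kinds of tests.

A **test of the first kind** consists of a taut path of length $L_n$ in $\Sigma$, a lift of it to $\Pi_n$, and a lift of it to $\Pi_{n'}$ with $n'\le n$. If $n'=n$, we require that the two lifts have the same sheets in $\Sigma_n$, but differ in $\Sigma_n$ or in $\delta_n$. The test *fails* if the values of $a_n$ along the first lift equal those of $a_{n'}$ along the second.

For the second kind we define a graph $\Lambda_n$ of *addresses*.

- A *lower* address is a cell $i<M_n$ together with the number of a pointer table of stage $n$. Two lower addresses are adjacent if the table numbers differ by at most 1, and the cells are equal, neighbouring, or joined by a pointer of one of the two tables.
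- An *upper* address is a cell of $I_{n+1}$ together with a vertex of $\Sigma_{n+1}$. Two upper addresses are adjacent if the cells are equal or neighbouring and the vertices are adjacent.
- The entry cell $(i,\xi)$, with the last table, is adjacent to the $k$ upper addresses $(i,\xi)$.

The degree of $\Lambda_n$ is bounded in terms of $\Sigma$. A path of $Y$ that lies in stage $n$ and the first $L_n+1$ levels of stage $n+1$ traces a walk in $\Lambda_n$.

A **test of the second kind** consists of:

- a taut path of length $L_n$ in $\Pi_n$;
- a number $j\le D$;
- two walks of length $L_n$ in $\Lambda_n$, whose addresses at each step are both lower or both upper;
- for each walk, a sequence of *times* mod $\ell_n\pi_j$, with steps in $\{0,\pm1\}$.

Let $e$ be an edge of the path and $J$ a line through its type. Each walk assigns *keys* to $(e,J)$, using its address at the source of $e$.

- At a lower address with cell $i$ and time $s$, the keys are the digits of $i$ and $\gamma_j(s-i)$.
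- At an upper address $(i,\xi)$, the keys are the digits of the serial number of $(i,\mathrm{wall}_J(\varepsilon),m(\varepsilon))$. Here $\varepsilon$ is the edge of $\Sigma_{n+1}$ with source $\xi$ and the letter of $e$.

We require that the keys are defined, and that at every edge some pair of corresponding keys of the two walks differs. The test *fails* if $f_n(e,J;y)=f_n(e,J;y')$ for all $e$, all $J$ and all corresponding keys $y,y'$.

**Lemma 7.2.** *The parameters can be chosen so that, for all $n\ge n_0$, the program finds colourings that fail no test, fits in $M_n$ cells, and fires in fewer than $\ell_n^{D/2}$ steps.*

*Proof.* Take $f_n$ uniformly at random, and regard its values as variables. Failure of a test is a system of linear equations.

For each edge $e$ of the first path, the system contains an equation $f_n(\zeta)=\text{const}$, or an equation $f_n(\zeta)-f_n(\zeta')=\text{const}$ with $\zeta\ne\zeta'$, in which the wall in $\zeta$ is a wall of $e$. For tests of the first kind with $n'=n$, this follows from Lemma 6.3(a). In the other cases it is immediate.

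By Lemma 6.3(b), these equations involve at least $c_0L_n$ variables. A spanning forest of the graph they define shows that their rank is at least $c_0L_n/2$. So each test fails with probability at most $q^{-c_0L_n/2}$.

The number of tests is at most $(D+1)\ell_n^{C_2}$, where $C_2$ depends on $C_1$ but not on $q$ or $D$. Since $L_n=2^{-n_1}\log_2\ell_n$, we can choose $q$ so that each test fails with probability at most $\ell_n^{-C_2-1}$. For large $n_0$, the expected number of failures is then less than 1.

The program uses the method of conditional expectations [AS]. It fixes the values of $f_n$ one at a time, without increasing the expected number of failures. Each conditional probability is computed by Gaussian elimination.

It remains to check the resources. Constants in $O(\cdot)$ may depend on all parameters except $n_0$. We track the exponents.

*Space.* In stage $n$ the program stores the covers up to $\Sigma_{n+2}$, the colourings up to $f_{n+1}$, and a bounded number of gadgets and pointer tables. Other tables are recomputed when needed. Tests are enumerated one at a time, and each is described by $O(\log\ell_n)$ bits. So the space is $O(\ell_n^{C_0})$, with $C_0$ independent of $C_1$, $q$ and $D$. We take $C_1>C_0$.

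*Time.* The time is $O(\ell_n^{C_3})$, where $C_3$ depends on $C_1$ but not on $q$ or $D$. We take $D>2C_3$.

The text of the program does not depend on $n_0$. So a large $n_0$ absorbs all the constants. ∎

From now on, $Y$ is the complex of §5.3 for these runs.

**Lemma 7.3.** *Take lifts to $\Pi_n$ and $\Pi_{n'}$, with $n'\le n$, of a taut path of length $L_n$. Suppose they have the same sheets in their last factors, and that $a_n$ along the first equals $a_{n'}$ along the second. Then $n=n'$ and the lifts coincide.*

*Proof.* No test of the first kind fails. So $n=n'$, and the lifts agree in $\Sigma_n$ and in $\delta_n$. If $n=n_0$, we are done. Otherwise they have the same sheets in $\Sigma_{n-1}$ and the same values of $a_{n-1}$. Apply induction to the first $L_{n-1}$ edges. ∎

## 8. Malnormality

### 8.1. Decorations

Let $e$ be an edge of $Y$ whose source is in stage $n$, at the cell $u$. The source and the letter of $e$ determine an edge of $\Pi_n$, which we also call $e$. The *decoration* of $e$ consists of the following data, for both lines $J$ through its type.

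- **(D1)** The memo of $u$.
- **(D2)** The sheets of $e$ in $\Sigma_n$ and $\Sigma_{n-1}$.
- **(D3)** The values $a_n(e,J)$ and $a_{n-1}(e,J)$.
- **(D4)** The values $f_n(e,J;y)$, where $y$ runs through the registers of $u$.
- **(D5)** The values $f_{n-1}(e,J;y)$, where $y$ runs through the digits of the serial number of $(i,\mathrm{wall}_J(e),m(e))$. Here $i$ is the ancestor of $u$ in $I_n$, and the wall and counter in this triple are taken in $\Sigma_n$.

Entries that refer to stage $n_0-1$ are left empty. The number $n$ is not recorded, so there are only finitely many decorations.

**Lemma 8.1.** *The decorations of all edges of a cell of $Y$ are determined by the image of the cell in $\Sigma$ and the decorations along any tenth of its boundary.*

*Proof.* The given part contains a tour. So for every state and every line $J$, it contains an $o$-edge at that state with type in $J$. Call these edges *samples*.

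In every factor of $\Pi_n$, edges of the cell with types in $J$ share their $J$-wall, and their counters differ by the difference of their offsets. Also, the sheet of one edge in a factor determines the sheets of all edges of the cell in that factor. Let $e$ be an edge of the cell. There are three cases.

*The source of $e$ is on the level of the bottom, or is a middle vertex.* Then the memo and the colours of $e$ are those of the samples at the same state.

*The source is a child in the same stage.* Its memo is determined by the memos in the parent's view, which the samples show. Entries (D3) and (D5) are those of the samples at the parent with the same offset.

By (R), each entry (D4) is an entry of a sample at the parent or at its left neighbour, with the same offset or the next one. The offset of $e$ lies in $\{-1,0,1\}$, so this sample exists.

*The source is the child of an entry cell of stage $n$.* The store of that cell gives the new memo and the sheet of $e$ in $\Sigma_{n+1}$. Together with the sheet in $\Sigma_n$, this gives $\delta_{n+1}(e)$. The store then gives (D4) and $f_{n+1}(e,J;0)$.

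A sample gives $a_n(e,J)$, and hence $a_{n+1}(e,J)$. Finally, (D5) is shown in entry (D4) of a sample at the entry cell, by the transfer registers for the letter of $e$.

None of these rules depends on the location of the cell. ∎

Let $X$ be the complex with vertex set $\mathbb Z/k$ whose edges are the decorated letters, and whose cells are the decorated cells, that occur in $Y$. It is finite.

By Lemmas 5.1 and 8.1, $X$ is $C'(1/10)$. By Lemmas 5.2(a) and 8.1, the map $Y\to X$ is complete. Put
$$G=\pi_1X,\qquad H=\pi_1Y .$$
Then $G$ is torsion-free hyperbolic, and $H$ is finitely generated by Lemma 5.2(b).

### 8.2. Separation

**Lemma 8.2.** *Let $v\ne v'$ be vertices of $Y$, with $v$ in stage $\bar n$ and $v'$ in a stage at most $\bar n$. Then no taut path of $X$ of length $L_{\bar n}$ lifts at both.*

*Proof.* Suppose $\eta$ and $\eta'$ are such lifts. By local injectivity, their corresponding vertices are all distinct. By completeness, their common image in $\Sigma$ is taut.

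If $\eta$ has no switch edge, then neither has $\eta'$. In this case let $n=\bar n$, and let $n'\le n$ be the stage of $\eta'$.

Otherwise, since stages are much higher than $L_{\bar n}$, the path $\eta$ crosses only one switch, alternately up and down. Say it lies between stages $n$ and $n+1$, where $n\in\{\bar n-1,\bar n\}$. The path $\eta'$ crosses switch edges at the same steps and in the same directions. So it too crosses only one switch, between stages $n'$ and $n'+1$, and $n'\le n$. Pass to subpaths of length $L_n$ that contain a switch edge.

In both cases, $\eta$ and $\eta'$ project to paths in $\Pi_n$ and $\Pi_{n'}$. By (D2) and (D3), Lemma 7.3 applies. So $n=n'$, and the projections are equal.

We claim that this common projection, together with the addresses and times of $\eta$ and $\eta'$, is a test of the second kind for a suitable $j$. Note that the letters show which vertices are middle vertices.

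*No switch edge.* The times of the two paths differ by a constant. If it is zero, then the cells differ at every step, and so do the position keys. If it is not zero, take $j$ from Lemma 7.1, which applies by Lemma 7.2. At every step, either the cells differ or the clock keys differ.

*A switch edge.* The two paths are then on the same level at every step. Below the switch their cells differ. Above it, either their cells differ or their vertices in $\Sigma_{n+1}$ differ. The sheets in $\Sigma_{n+1}$ agree by (D2), so by Lemma 6.3(a) one of the two serial numbers differs.

This proves the claim. The two paths have equal entries (D4) at lower addresses and equal entries (D5) at upper addresses. So the test fails, contradicting Lemma 7.2. ∎

Lemmas 2.2 and 8.2 give the goal of this section.

**Lemma 8.3.** *The group $H$ is a finitely generated malnormal subgroup of $G$.*

## 9. Proof of Theorem A

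### 9.1. The second vertex group

Let $S$ be a group with six marked generators, named as in Section 3. For a relator $\rho=g_1\cdots g_{2t}$ and $0\le i\le t$, put
$$\lambda^1_i=g_1\cdots g_i,\qquad \lambda_i^2=(g_{2t-i+1}\cdots g_{2t})^{-1}.$$
For adjacent positions $i,i'$, the element $(\lambda_i^\varsigma)^{-1}\lambda_{i'}^\varsigma$ is a generator or its inverse. It can be read from the output symbols at $i$ and $i'$.

Modify $\Sigma$ as follows.

- Delete the middle letters.
- Move the middle ends of all $z$- and $y$-letters to a new vertex $*$, with local group $S$.
- In each rung of side $\varsigma$, replace the middle letter by the element $(\lambda_i^\varsigma)^{-1}\lambda_{i'}^\varsigma$ of $S$, where $i$ is the even position.

Let $G_S$ be the fundamental group of this complex of groups. If $F_6$ is the free group on the six generators, then $G_{F_6}$ is finitely presented, and $G_S$ is its quotient by the relators of $S$.

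**Lemma 9.1.** *The group $G_S$ acts on a simply connected complex $\Delta_S$ that develops this complex of groups and has pieces of length at most 1. The group $S$ embeds in $G_S$ as an absorbing subgroup.*

*Proof.* Two consecutive letters still determine a cell, since the two $z$-letters of a rung name both views and the side. So all local developments have simple links. The links are bipartite, with incoming and outgoing edges as the two parts.

The cells are $k$-gons and $(k-1)$-gons. Make the $(k-1)$-gons regular right-angled hyperbolic polygons. Make the $k$-gons regular with the same side length, so that their angles are obtuse. The link condition holds.

By [BH, III.$\mathcal C$.4.17], the complex of groups is developable, and $\Delta_S$ is CAT$(-1)$. Edges and cells have trivial stabilizers. Vertex stabilizers are trivial or conjugate to $S$. An element that fixes two points fixes the geodesic between them, so it is trivial. Hence $S$ is malnormal.

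By small cancellation, the relative isoperimetric function of $G_S$ with respect to $S$ is linear. So $G_S$ is hyperbolic relative to $S$ [Os1]. It acts acylindrically on its relative Cayley graph [Os2, Proposition 5.2], which is equivariantly quasi-isometric to $\Delta_S$.

A subgroup with bounded orbits fixes a point, so it is conjugate into $S$. In a virtually cyclic subgroup with a loxodromic element, a finite normal subgroup fixes more than one point, so it is trivial. Such a subgroup is therefore $\mathbb Z$ or $D_\infty$. The trichotomy of §2.2 completes the proof. ∎

### 9.2. The second embedding of $H$

Map the edges of $Y$ to paths in this complex of groups as follows.

- A middle edge goes to the trivial path.
- A $z$-edge of side $\varsigma$ at $m_i$ goes to $z\,(\lambda_i^\varsigma)^{-1}$ if $i$ is even, and to $\lambda_i^\varsigma\,z$ if $i$ is odd.
- The $y$-edge at $m_0$ goes to $y$, and the $y$-edge at $m_t$ goes to $\lambda_t^1\,y$.
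- Every other edge goes to its letter.

The boundary of every cell of $Y^-$ goes to a defining relator. So we obtain a homomorphism
$$\varphi_S:\pi_1Y^-\to G_S .$$
The boundary of the check cell for $\rho$ goes to a conjugate of
$$(\lambda_t^2)^{-1}\lambda^1_t=g_{t+1}\cdots g_{2t}\,g_1\cdots g_t, \tag{9.1}$$
which is a conjugate of $\rho$.

**Lemma 9.2.** *Let $S=\bar R^+$, where $\bar R$ is any quotient of $R$. Then $\varphi_S$ induces an injective homomorphism $H\to G_S$.*

*Proof.* All the relators hold in $S$, so $\varphi_S$ factors through $H$ by (9.1).

Collapse each lifted middle path of $Y$ to a point. The resulting complex $Y'$ is homotopy equivalent to $Y$. The formulas above give an $H$-equivariant combinatorial map $\tilde Y'\to\Delta_S$. We check that it is complete.

Away from the collapsed vertices, local injectivity follows from Lemma 5.2(a). At a collapsed vertex, the $z$-edge of side $\varsigma$ at $m_i$ goes to the edge specified by its letter and the element $\lambda_i^\varsigma\in S$. In $S$ we have $\lambda_i^2=g_1\cdots g_{2t-i}$. If two $z$-edges have the same letter, then they have the same side, and their positions lie in the same class. By Lemma 3.1, their elements are then different. The two $y$-edges have different letters. So the map is locally injective.

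A path whose image runs along a tenth of a cell of $\Delta_S$ includes $k/25$ consecutive edges of its bottom. By Lemma 5.2(a), these edges lie on a cell of $\tilde Y'$. The image of that cell is the given one, since pieces have length at most 1. By local injectivity the whole path runs along it.

By Lemma 2.1, the map is injective on vertices. As $H$ acts freely on $\tilde Y'$, the homomorphism is injective. ∎

### 9.3. Conclusion

By Lemmas 8.3 and 9.2 we may form the amalgam
$$\Gamma=G_{R^+}*_HG .$$

**Condition (1).** Let $h_1,\dots,h_r$ be a basis of $\pi_1Y^-$. Let $\Gamma_0$ be the quotient of $G_{F_6}*G$ that identifies each $\varphi_{F_6}(h_i)$ with the image of $h_i$ in $G$. The group $\Gamma_0$ is finitely presented, and $\Gamma$ is its quotient by the relators $\rho$ of $R^+$.

Each $\rho$ has a check cell in $Y$, by Lemma 5.2(b). The boundary of this cell is trivial in $G$, and $\varphi_{F_6}$ sends it to a conjugate of $\rho$. So $\rho=1$ already holds in $\Gamma_0$. Hence $\Gamma=\Gamma_0$.

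**Conditions (2) and (4).** Each inclusion in
$$R\le R^+\le G_{R^+}\le\Gamma$$
is absorbing, by Lemmas 3.1, 9.1 and 2.3 respectively. So $R$ is absorbing in $\Gamma$.

**Condition (3).** Let $\bar R$ be a quotient of $R$. By Lemma 9.2, the amalgam $G_{\bar R^+}*_HG$ is defined, and it contains $\bar R$. The natural map from $\Gamma$ onto this amalgam restricts to the quotient map $R\to\bar R$. So its kernel meets $R$ exactly in the kernel of $R\to\bar R$.

**Condition (5).** Let $g$ be an element that is not conjugate into $R$. By (4), $\langle g\rangle$ is infinite. The centralizer of $g$ has an infinite cyclic central subgroup, so it is neither dihedral nor acylindrically hyperbolic. By (4) it is cyclic.

A Baumslag–Solitar group has a commensurated infinite cyclic subgroup, and it is neither cyclic nor dihedral. By (4), any such subgroup of $\Gamma$ is conjugate into $R$. ∎
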